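\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\Op}{\operatorname{Op}}

\begin{document}
\title[Liouville entropy and generic Weyl remainders]{Positive Liouville entropy in positive curvature, and generic Weyl remainders, via Ma\~n\'e perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the round sphere is a $C^\infty$ limit of Riemannian metrics with positive Liouville entropy, and that on no closed manifold of dimension at least two is a power saving in Weyl's law a Baire generic property. Both results come from the control of the nonlinear return map of a closed geodesic by conformal factors.
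\end{abstract}
\maketitle

\section{Introduction}

By the Maupertuis principle, the geodesics of the metric $e^{2u}g$ are the zero energy orbits of the Hamiltonian $|p|_g^2-e^{2u(q)}$. A conformal change is thus a perturbation by a potential, in the sense of Ma\~n\'e. Like any change of Riemannian metric, it cannot be localized in phase space, and for this reason many constructions available for symplectic maps have no known Riemannian counterpart. We show that, near an elliptic closed geodesic, potentials are nevertheless flexible enough to settle two problems.

The first problem is whether a Riemannian metric of positive curvature can have a geodesic flow of positive entropy with respect to the Liouville measure; see \cite{BM,BI} for the context. Metrics of positive Liouville entropy on $S^2$ were built by Donnay \cite{Do} and by Burns and Gerber \cite{BG}, using regions of negative curvature (see \cite{BGR} for recent examples on products of spheres). Knieper and Weiss \cite{KW} obtained positive \emph{topological} entropy in positive curvature. Burago and Ivanov \cite{BI} obtained positive Liouville entropy for \emph{Finsler} perturbations of the round $S^4$. For maps of the disc, the analogous question was a conjecture of Herman, proved by Berger and Turaev \cite{BT}. To our knowledge the Riemannian question has remained open.

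The second problem concerns the eigenvalues $\lambda_j^2$ of the Laplacian of a closed manifold $(M,g)$ of dimension $n\geq2$, and the remainder
$$
E_g(\lambda):=\#\{j:\lambda_j\leq\lambda\}-c_n\operatorname{vol}(M,g)\lambda^n
$$
in Weyl's law. It is always $O(\lambda^{n-1})$. It is $o(\lambda^{n-1})$ for a generic metric, by the theorem of Duistermaat and Guillemin \cite{DG} and the bumpy metric theorem \cite{An}. Canzani and Galkowski record in \cite[\S1.4]{CG1} the belief of many experts that a Baire generic metric satisfies $E_g(\lambda)=O(\lambda^{n-1-\delta})$ for some $\delta>0$. In \cite{CG2}, they gain a power of $\log\lambda$ for metrics of finite regularity which are typical in a measure theoretic sense. For these metrics they also bound the number $c_g(T)$ of primitive closed geodesics of length at most $T$ by the exponential of a power of $T$. They suspect there that such estimates are not Baire generic, and point out that no proof of this is known for $c_g$. For diffeomorphisms the corresponding fact is due to Kaloshin \cite{Ka}, see also \cite{As}. Individual manifolds whose remainder is $o(\lambda^{n-1})$ without any power saving were found by Taylor \cite{Ta}.

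Our starting point is the method of Aslani and Bernard \cite{AB}, which extends that of Rifford and Ruggiero \cite{RR}. They place the potential near a piece of orbit whose projection is visited only once, and treat it as the control of a non-autonomous system, the rest of the orbit contributing a fixed map. They steer in this way the linearized return map, and deduce that degenerate orbits are exceptional. We steer the nonlinear return map, in order to create very degenerate orbits.

Let $\gamma$ be a primitive closed geodesic of length $T$. As in \cite{AB}, a time $t$ is called \emph{neat} if $\gamma(s)\neq\gamma(t)$ whenever $s\neq t \bmod T$. The branches of $\gamma$ at a self-intersection are never tangent, so only finitely many times of $[0,T]$ fail to be neat. For small $u\in C^\infty(M)$, we denote by $P_u$ the return map of the geodesic flow of $e^{2u}g$ to a section transverse to $\gamma$ at time $0$. In the coordinates of Section \ref{sec-nf}, it is a symplectic map defined near $0\in\R^{2n-2}$.

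\begin{definition}
The closed geodesic $\gamma$ is called
\begin{itemize}
\item \emph{focusing} if $n=2$ and each normal Jacobi field vanishes at some neat time of $]0,T[$;
\item \emph{elliptic} if the eigenvalues of $dP_0(0)$ are simple and of modulus one;
\item \emph{periodic to order $m$} if the $m$-jet of $P_0$ at $0$ is symplectically conjugate to a linear map of finite order.
\end{itemize}
\end{definition}

The great circles of the round $S^2$ are focusing. Along a focusing geodesic, potentials are locally as powerful as arbitrary symplectic perturbations:

\begin{theorem}\label{thm-map}
Let $\gamma$ be a focusing closed geodesic of a surface $(M,g)$. There exist closed discs $D\subset D'$ centered at $0$ with the following property. For each neighborhood $U$ of $0$ in $C^\infty(M)$, every symplectic embedding $D'\to\R^2$ which is sufficiently $C^\infty$ close to $P_0$ coincides on $D$ with $P_u$ for some $u\in U$.
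\end{theorem}

The proof, given in Section \ref{sec-map}, combines the inversion of a Radon transform with the Nash--Moser theorem, as in Guillemin's construction of Zoll surfaces \cite{Gu}. A potential depends on $n$ variables and a generating function on $2n-2$ variables, so that we do not expect such a statement when $n\geq3$. Finite jets can still be controlled, and this is enough for our second perturbation result.

\begin{theorem}\label{thm-jet}
Assume that $(M,g)$, of any dimension $n\geq2$, has an elliptic closed geodesic. Let $U$ be a neighborhood of $0$ in $C^\infty(M)$ and let $m\geq1$. There exists $L>0$ such that, for each integer $p$, some metric $e^{2u}g$ with $u\in U$ has $p$ distinct primitive closed geodesics of length less than $L$ which are elliptic and periodic to order $m$.
\end{theorem}

Note that $L$ does not depend on $p$. The proof is in Section \ref{sec-jet}. The control of jets follows Klingenberg and Takens \cite{KT}, see also \cite{CM} for potentials. The idea of looking for degenerate periodic points in the resonant zones around an elliptic point comes from the work of Gelfreich and Turaev \cite{GT} on area preserving maps. Orbits of a similar kind were found in planar billiards by Callis \cite{Ca}.

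From these two theorems and the theorem of Berger and Turaev, we deduce in Section \ref{sec-ent} a positive answer to the first problem.

\begin{theorem}\label{thm-ent}
\emph{(a)} For each $n\geq2$, every $C^\infty$ neighborhood of the round metric of $S^n$ contains a Riemannian metric with positive Liouville entropy. In particular, there exist such metrics with positive curvature.

\emph{(b)} If a closed surface $(M,g)$ has an elliptic closed geodesic, then $e^{2u}g$ has positive Liouville entropy for some arbitrarily small $u\in C^\infty(M)$.
\end{theorem}

The second problem has a negative answer, proved in Section \ref{sec-weyl}. Let $\mG$ be either the space of all smooth metrics on $M$ or one conformal class, with the $C^\infty$ topology. Let $\mE\subset\mG$ be the open set of metrics which have an elliptic closed geodesic.

\begin{theorem}\label{thm-weyl}
For every closed manifold of dimension $n\geq2$, the set $\mE$ is not empty. Let $\varepsilon$ and $\Psi$ be positive continuous functions on $[1,\infty[$, with $\varepsilon(\lambda)\to0$ at infinity. There is a countable union $\mF$ of closed nowhere dense subsets of $\mE$ such that each $g\in\mE-\mF$ has the following properties.
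\begin{itemize}
\item[(a)] There is no $\delta>0$ such that $E_g(\lambda)=O(\lambda^{n-1-\delta})$.
\item[(b)] If $n=2$, then $E_g(\lambda)$ is not $O(\varepsilon(\lambda)\lambda)$.
\item[(c)] $\limsup_{T\to\infty}c_g(T)/\Psi(T)=\infty$.
\end{itemize}
\end{theorem}

On surfaces, the generic estimate $o(\lambda)$ is thus optimal. For $n\geq3$, we do not decide whether a logarithmic gain is generic. Some restriction on the metrics is necessary in (c), since $c_g$ grows exponentially in negative curvature.

\medskip
\textit{Notations.} We set $d=n-1$ and write $z=(x,\xi)$ for the points of $\R^{2d}$. The Hamiltonian vector field of a function $G$ is $X_G$. We denote by $j^m_zF$ the $m$-jet of a map $F$ at $z$, including the value $F(z)$, and by $\mJ^m$ the manifold of $m$-jets at $0$ of symplectic local diffeomorphisms of $\R^{2d}$. Jets at other points are identified with elements of $\mJ^m$ by translating the source. The jets which fix $0$ form a Lie group, whose Lie algebra consists of the polynomial Hamiltonians with terms of degree $2$ to $m+1$. For $k\in\Z^d$ we set $|k|=\sum|k_i|$.

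\section{Normal form along a closed geodesic}\label{sec-nf}

Let $e_1(t),\dots,e_d(t)$ be a parallel orthonormal frame of the normal bundle of $\gamma$. We pull everything back by the Fermi map $(t,x)\mapsto\exp_{\gamma(t)}\sum x_ie_i(t)$, which is a local diffeomorphism for small $x$, and denote by $(\tau,\xi)$ the momenta. Near $\tau=1$, $z=0$, $u=0$, the equation $|(\tau,\xi)|_g^2=e^{2u}$ can be solved as $\tau=-K(t,z,u)$. Here $K$ is a smooth function of finitely many real variables, and
\begin{equation}\label{eq-K}
K(t,z,u)=-1-u+\tfrac12|\xi|^2+\tfrac12\langle R(t)x,x\rangle+O(|z|^3+|u||z|+u^2),
\end{equation}
where $R(t)$ is the curvature matrix along $\gamma$.

The geodesics of $e^{2u}g$ close to $\gamma$, parametrized by $t$, are the orbits of the non-autonomous Hamiltonian $K(t,z,u(t,x))$. We denote by $\psi^t_u$ its flow from time $0$, and by $x_u(t,z)$ the $x$ component of $\psi_u^t(z)$. Then $P_u=O\circ\psi_u^T$, where $O$ is the fixed linear map induced by the holonomy of the frame. The Liouville measure induces the Lebesgue measure on the section. The variation of constants gives
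\begin{equation}\label{eq-var}
\begin{gathered}
\partial_s|_{s=0}\,P_{u+sh}=dP_u\cdot X_{G},\\
G(z)=\int_0^T\partial_uK\big(t,\psi^t_u(z),u(t,x_u(t,z))\big)\,h\big(t,x_u(t,z)\big)\,dt .
\end{gathered}
\end{equation}

Following \cite{AB}, we call $u$ \emph{admissible} if $u$ and $du$ vanish along $\gamma$. Then $\gamma$ is still a geodesic, of length $T$, and $R(t)$ is replaced by $R(t)-\partial_x^2u(t,0)$. In this case we set
$$
\ell_t:=\partial_zx_u(t,0):\R^{2d}\to\R^d .
$$
The curves $t\mapsto\ell_tz$ are the normal Jacobi fields, and the kernel of $\ell_t$ is Lagrangian.

Let $J\subset\,]0,T[$ be a compact set of neat times. If $b_0>0$ is small enough, no point of $J\times\{|x|\leq b_0\}$ has the same image in $M$ as another point of $[0,T]\times\{|x|\leq b_0\}$. A smooth function supported in $J\times\{|x|<b_0\}$ is therefore the pull-back of a function on $M$, which the orbits close to $\gamma$ feel only for $t\in J$. We call it a \emph{potential over $J$}.

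\section{Perturbing the return map on a surface.}\label{sec-map}

This section contains the proof of Theorem \ref{thm-map}. We use the vocabulary of Hamilton \cite{Ha}, and his form of the Nash--Moser theorem \cite[III.1.1.3]{Ha}: \emph{a smooth tame map between tame Fr\'echet spaces, whose differential has a smooth tame family of right inverses, is locally surjective.} Recall that products, compositions, integrals, inverses of diffeomorphisms and flows of vector fields are smooth tame operations on functions defined on compact domains.

Here $d=1$, and $\ell_t$ (computed for $u=0$) is a linear form on $\R^2$. The Wronskian satisfies $|\det(\ell_t,\dot\ell_t)|=1$, so $t\mapsto\R\ell_t$ is a local diffeomorphism to the projective line. Since $\gamma$ is focusing, its restriction to the neat times of $]0,T[$ is onto. We choose finitely many compact intervals $J_i$ of neat times on which it is injective, and whose interiors have images covering the projective line. Pulling back a partition of unity, we get smooth functions $\beta_i$ supported in the interior of $J_i$ such that
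\begin{equation}\label{eq-part}
\sum_i\beta_i(t_i(\zeta))=1\qquad\text{for each covector }\zeta\neq0 .
\end{equation}
In this sum $t_i(\zeta)$ is the time of $J_i$ at which $\zeta\in\R\ell_t$, and the term is omitted if there is no such time. We set $\beta=\sum\beta_i$ and $J=\cup J_i$.

Let $B_j\subset\R^2$ be the closed disc of radius $j$. We fix $b$ such that $|\ell_tz|\leq b-1$ on $[0,T]\times B_6$. We also fix a smooth function $\kappa(t,x)$, compactly supported in $J\times\R$ and equal to $1$ on $\operatorname{supp}\beta\times[-b,b]$, and a closed disc $\Omega$ containing its support. For small $\rho>0$ and $w\in C^\infty(\Omega)$, the function
$$
u(t,x)=\rho^2(\kappa w)(t,x/\rho)
$$
is a potential over $J$. In the rest of the section we use $z/\rho$ as variable, still denoted by $z$, and write $P_w$, $x_w$ instead of $P_u$, $x_u$. By (\ref{eq-K}), the Hamiltonian becomes
$$
\rho^{-2}\big(1+K(t,\rho z,\rho^2\kappa w)\big)=\tfrac12\xi^2+\tfrac12R(t)x^2-\kappa w+O(\rho),
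$$
and it is smooth in $\rho$ up to $\rho=0$. The function $G$ of (\ref{eq-var}) becomes
$$
G_wh(z)=-\int_0^T\mu_w(t,z)\,(\kappa h)(t,x_w(t,z))\,dt .
$$
The functions $x_w$ and $\mu_w$ depend on $w$ in a smooth tame way. They converge to $\ell_tz$ and to $1$ in $C^\infty([0,T]\times B_6)$ when $(\rho,w)\to0$.

\begin{proposition}\label{prop-inv}
If $\rho$ is small enough, there is a smooth tame family of linear maps $V_w:C^\infty(B_4)\to C^\infty(\Omega)$, defined for $w$ near $0$, such that $G_wV_wf=f$ on $B_4$.
\end{proposition}

Let us first see how this implies the theorem.

\begin{proof}[Proof of Theorem \ref{thm-map}]
We fix such a $\rho$. A symplectic embedding $(x,\xi)\mapsto(X,\Xi)$ of $B_{j+1}$ which is close to the identity has a generating function $F$ on $B_j$, characterized by
$$
\xi=\Xi+\partial_xF(x,\Xi),\qquad X=x+\partial_\Xi F(x,\Xi),\qquad F(0)=0 .
$$
Let $F_w\in C^\infty(B_5)$ be the generating function of $P_0^{-1}\circ P_w$, and let $\iota_w(x,\Xi)=(x,\Xi+\partial_xF_w(x,\Xi))$. The map $w\mapsto F_w|_{B_2}$ is smooth and tame from a neighborhood of $0$ in $C^\infty(\Omega)$ to the tame space $\{F\in C^\infty(B_2):F(0)=0\}$. By (\ref{eq-var}) and the Hamilton--Jacobi equation, its differential is
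$$
h\longmapsto (G_wh)\circ\iota_w-G_wh(\iota_w(0)).
$$
Given $F$ in the target space, we extend it to a function $\tilde F$ supported in $B_3$ by a fixed linear tame extension operator, and set $h=V_w(\tilde F\circ\iota_w^{-1})$. As $\iota_w$ is close to the identity, this defines a smooth tame family of right inverses of the differential.

By the Nash--Moser theorem, the image of each neighborhood of $0$ is a neighborhood of $0$. If $Q:B_3\to\R^2$ is symplectic and close enough to $P_0$, the generating function of $P_0^{-1}\circ Q$ is thus equal on $B_2$ to $F_w$, with $w$ as small as we wish. Then $P_w=Q$ on $B_1$. We take $D=B_1$ and $D'=B_3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-inv}]
In the limit $(\rho,w)\to0$, the equation $G_wh=f$ asks for a decomposition of $f$ into plane waves. We adapt the usual formula to the curved waves $x_w(t,\cdot)$, as in \cite{Be}. For $f$ smooth and supported inside $B_5$, set
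$$
H_wf(t,x)=-\frac{\beta(t)}{(2\pi)^{2}}\int_\R|\sigma|\int_{\R^2}e^{i\sigma(x-x_w(t,z'))}f(z')\,dz'\,d\sigma .
$$
Up to the factor $-\beta(t)/2\pi$, this is $|D_x|$ applied to the push-forward of $f\,dz'$ by $x_w(t,\cdot)$. The push-forward is computed by integrating in the second of the coordinates $(x_w(t,z'),\dot\ell_tz')$, which are close to linear coordinates on $B_6$. Hence $H_wf\in C^\infty(\Omega)$ is smooth and tame in $(w,f)$.

For $z,z'\in B_5$ we write $x_w(t,z)-x_w(t,z')=L_w(t,z,z')(z-z')$, where
$$
L_w(t,z,z')=\int_0^1\partial_zx_w\big(t,z'+\theta(z-z')\big)\,d\theta
$$
is close to $\ell_t$. We have $\kappa(t,x_w(t,z))=1$ for $t\in\operatorname{supp}\beta$. In the oscillatory integral giving $G_wH_wf$, we split $\beta=\sum\beta_i$ and replace the variables $(t,\sigma)\in J_i\times\R$ by $\zeta=\sigma L_w(t,z,z')$. The Jacobian is $|\sigma||\det(L_w,\partial_tL_w)|$, and we obtain on $B_5$
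$$
G_wH_wf(z)=\Op(a_w)f(z):=\frac1{(2\pi)^{2}}\iint e^{i\zeta\cdot(z-z')}a_w(z,z',\zeta)f(z')\,dz'\,d\zeta,
$$
$$
a_w(z,z',\zeta)=\sum_i\frac{\mu_w\,\beta_i}{|\det(L_w,\partial_tL_w)|}.
$$
The term of index $i$ is evaluated at the time of $J_i$ for which $\zeta\in\R L_w(t,z,z')$. The amplitude $a_w$ is homogeneous of degree $0$ in $\zeta$. As an element of $C^\infty(B_5\times B_5\times S^1)$ it is smooth and tame in $w$, and by (\ref{eq-part}) it tends to $1$ when $(\rho,w)\to0$.

Let $\chi$ be a smooth function supported inside $B_5$ and equal to $1$ on $B_4$. We set
$$
e_w=\chi(z)(a_w-1)\chi(z'),\qquad A_w=\mathrm{Id}+\Op(e_w),
$$
and denote by $\|\cdot\|_s$ the norm of $H^s(\R^2)$. For any amplitude $e$ of this type,
$$
\|\Op(e)f\|_0\leq C\|e\|_{C^5}\|f\|_0,\qquad
[\partial_j,\Op(e)]=\Op\big((\partial_{z_j}+\partial_{z'_j})e\big).
$$
Indeed, taking the Fourier transform of $e$ in $(z,z')\in\R^4$ writes $\Op(e)$ as an absolutely convergent integral of bounded Fourier multipliers composed with modulations. The commutator formula is an integration by parts.

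For $\rho$ and $w$ small, we thus have $\|e_w\|_{C^6}\leq1$ and $\|A_w-\mathrm{Id}\|_{L^2\to L^2}\leq1/2$. So $A_w$ is invertible on $L^2$. Commuting with derivatives (with difference quotients, to obtain the regularity), we see that $\phi=A_w^{-1}f$ satisfies
$$
\|\phi\|_s\leq C_s\Big(\|f\|_s+\sum_{j=1}^s\|e_w\|_{C^{5+j}}\|\phi\|_{s-j}\Big).
$$
By interpolation, each term of the sum is at most $C_s(\|\phi\|_{s-1}+\|e_w\|_{C^{5+s}}\|\phi\|_0)$. An induction on $s$ gives the tame estimate
$$
\|A_w^{-1}f\|_s\leq C_s\big(\|f\|_s+\|e_w\|_{C^{5+s}}\|f\|_0\big).
$$
The identity $A_w^{-1}-A_{w'}^{-1}=A_w^{-1}(A_{w'}-A_w)A_{w'}^{-1}$ shows that $(w,f)\mapsto A_w^{-1}f$ is continuous, and then that it is smooth with tame derivatives.

Finally, we extend $f\in C^\infty(B_4)$ to a function $\tilde f$ supported in $B_5$ by a linear tame extension operator, and set $\phi=A_w^{-1}\tilde f$ and $V_wf=H_w(\chi\phi)$. On $B_4$ we have $G_wV_wf=\Op(a_w)(\chi\phi)=A_w\phi=f$.
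\end{proof}

\section{Perturbing the jets in any dimension.}\label{sec-jet}

We turn to Theorem \ref{thm-jet}. An admissible potential is called \emph{general on an interval $J$} if, for each $j\geq1$ and each non-trivial subinterval $J'\subset J$, the polynomials
$$
z\longmapsto(\eta\cdot\ell_tz)^j,\qquad\eta\in\R^d,\ t\in J',
$$
span the homogeneous polynomials of degree $j$ on $\R^{2d}$. This property depends only on the curvature matrix on $J$, because a modification elsewhere composes all the maps $\ell_t$, $t\in J$, with the same linear isomorphism. We need two lemmas, whose proofs are postponed.

\begin{lemma}\label{lem-sub}
\emph{(i)} The potentials which are general on $]0,T[$ are dense in the space of admissible potentials.

\emph{(ii)} Let $u_0$ be general on a compact interval $J$ of neat times, and let $m\geq1$. There is a finite dimensional space $W$ of potentials over $J$ such that $W\ni v\mapsto j_0^mP_{u_0+v}\in\mJ^m$ is a submersion at $0$. There is also a finite dimensional space of admissible potentials over $J$ on which $v\mapsto dP_{u_0+v}(0)\in Sp(2d)$ is a submersion at $0$.
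\end{lemma}

\begin{lemma}\label{lem-tors}
Let $F$ be a symplectic germ at a point $z_0$, which fixes each point of a Lagrangian submanifold containing $z_0$. Then $j^m_{z_0}F$ is a limit of jets which fix $z_0$ and are symplectically conjugate to linear maps of finite order with simple eigenvalues.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm-jet}]
Let $\gamma$ be the elliptic geodesic. We may assume that $U$ is an open ball for the $C^r$ norm, $r\geq2$, and we fix an integer $\nu\geq m+r+1$.

\textit{Step 1: a resonant torus.} Let $J_1,J_2$ be disjoint compact intervals of neat times. We take a general potential in $U$ for which $\gamma$ is still elliptic. The $d$ rotation angles define a local submersion on the open set of elliptic matrices. By Lemma \ref{lem-sub}, adding admissible potentials over $J_1$, we get a smooth family $u_s\in U$, indexed by an open set of $\R^d$, such that $dP_{u_s}(0)$ has the rotation angles $s$. Each $u_s$ is general on $J_2$.

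We choose in this open set a vector $\alpha\in2\pi\mathbb{Q}^d$ such that $k\cdot\alpha\notin2\pi\Z$ for $0<|k|\leq\nu+1$. Let $Y$ be the rotation of angles $\alpha$ of $(\R^2)^d$, and let $q$ be its order. We will prove the theorem with $L=qT+1$.

Let $I=(I_1,\dots,I_d)$ be the actions in the $d$ planes. For $s$ near $\alpha$, the Birkhoff normal form provides symplectic coordinate changes $\Theta_s$ fixing $0$, and polynomials $h_s(I)$ with $\nabla h_s(0)=s$, all smooth in $s$, such that
$$
P_{u_s}=\Theta_s\circ N_s\circ\Theta_s^{-1}+O(|z|^{\nu+1}).
$$
Here $N_s$ is the rotation of angles $\nabla h_s(I)$. For small $\rho>0$, the implicit function theorem gives $s=s(\rho)=\alpha+O(\rho^2)$ such that $\nabla h_s(\rho^2,\dots,\rho^2)=\alpha$. For this value of $s$ we write $P=P_{u_s}$ and $Q=\Theta_sN_s\Theta_s^{-1}$. If $\mathbb T=\{I=(1,\dots,1)\}$, then $Q^q$ fixes each point of the Lagrangian torus $\Theta_s(\rho\mathbb T)$.

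\textit{Step 2: separating the projections.} Let $\Lambda_t=\ell_t\circ d\Theta_\alpha(0)$, where $\ell_t$ is computed for $u_\alpha$, and let $t_0$ be an interior point of $J_2$. We claim that there exist $\zeta_1,\dots,\zeta_p\in\mathbb T$ such that the $pq$ points
$$
\Lambda_{t_0}Y^j\zeta_k,\qquad 0\leq j<q,\quad 1\leq k\leq p,
$$
are distinct. By analyticity, it is enough to check that no difference of two of them vanishes identically on $\mathbb T^p$. For two different values of $k$, this holds because $\Lambda_{t_0}$ is not constant on $\mathbb T$. For the same $k$ and $j\neq j'$, the range of $Y^j-Y^{j'}$ is a non-zero symplectic subspace, so it is not contained in the Lagrangian subspace $\ker\Lambda_{t_0}$. As $\mathbb T$ spans $\R^{2d}$, the claim follows.

We choose $c>0$ and an interval $J\subset J_2$ around $t_0$ on which the points $\Lambda_tY^j\zeta_k$ stay at mutual distance at least $6c$. Let $W$ be the space given by Lemma \ref{lem-sub} for $u_\alpha$, $J$ and $m$. None of these choices depends on $\rho$, which now tends to $0$.

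\textit{Step 3: correcting each orbit during one turn.} Set $z_k=\Theta_s(\rho\zeta_k)$. By Lemma \ref{lem-tors} there is a symplectic germ $F_k$ fixing $z_k$, whose $m$-jet is conjugate to a linear map of finite order with simple eigenvalues, and lies within $\rho^{\nu+1}$ of $j^m_{z_k}Q^q$. Since $P^q-Q^q$ vanishes to order $\nu$ at $0$, the jets $j^m_{z_k}(P^{1-q}\circ F_k)$ and $j^m_{z_k}P$ differ by $O(\rho^{\nu+1-m})$. The map $(s,z,v)\mapsto j_z^mP_{u_s+v}$ is smooth, and it is a submersion in $v\in W$ at $(\alpha,0,0)$. Hence there exists $v_k\in W$ such that
$$
j^m_{z_k}P_{u_s+v_k}=j^m_{z_k}(P^{1-q}\circ F_k),\qquad\|v_k\|=O(\rho^{\nu+1-m}).
$$
Set $z_{k,0}=z_k$ and $z_{k,j}=P^{j-q}(z_k)$ for $0<j<q$. The curves
$$
x_{k,j}(t):=x_{u_s}(t,z_{k,j})=\rho\Lambda_tY^j\zeta_k+O(\rho^2)
$$
stay at mutual distance at least $5c\rho$ for $t\in J$. Let $\chi$ be a smooth function on $\R^d$, equal to $1$ on the unit ball and supported in the ball of radius $2$, and let
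$$
v(t,x)=\sum_{k=1}^p\chi\Big(\frac{x-x_{k,0}(t)}{c\rho}\Big)v_k(t,x).
$$
Then $\|v\|_{C^r}=O(\rho^{\nu+1-m-r})$, so that $u:=u_s+v$ belongs to $U$ for small $\rho$.

The orbit of $z_k$ for the potential $u_s+v_k$ deviates from $x_{k,0}$ by $o(\rho)$, hence $P_u=P_{u_s+v_k}$ near $z_k$. The curves $x_{k,j}$ with $j\neq0$ avoid the support of $v$, hence $P_u=P$ near the corresponding points $z_{k,j}$. It follows that the $pq$ distinct points $z_{k,j}$ form $p$ periodic orbits of $P_u$, and that $j^m_{z_k}P_u^q=j^m_{z_k}F_k$. The corresponding closed geodesics are primitive, distinct, elliptic and periodic to order $m$. Their lengths tend to $qT$.
\end{proof}

\begin{remark}\label{rem-wind}
These geodesics wind $q$ times around $\gamma$, inside an arbitrarily small neighborhood of $\gamma$ in phase space. Moreover $q>\nu$, so $q$ can be made as large as we wish.
\end{remark}

\begin{proof}[Proof of Lemma \ref{lem-sub}]
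We begin with (ii). In the notations of (\ref{eq-var}), we must show that the Taylor polynomial of degree $m+1$ of $G$ is arbitrary, up to a constant. If $h=\beta(t)(\eta\cdot x)^j$ near $x=0$, with $\beta$ supported in $J$, then
$$
G(z)=-\int\beta(t)(\eta\cdot\ell_tz)^j\,dt+O(|z|^{j+1}).
$$
The leading terms span the homogeneous polynomials of degree $j$. Taking $j=1,\dots,m+1$ gives the first claim, and taking only $j=2$ gives the second one.

For (i), fix $j$ and a compact interval $J'$ of neat times with rational ends. The spanning condition for $(j,J')$ is open. By the Baire theorem it suffices to obtain it by a small modification of the curvature matrix $R$, and we may shorten $J'$ for this purpose. We can then assume that the equation $\ddot A+RA=0$ has an invertible matrix solution on $J'$ such that $A^T\dot A$ is symmetric. In suitable linear coordinates $z=(a,b)$ we have
$$
\ell_tz=A(t)(a+S(t)b),\qquad S(t)\text{ symmetric},\qquad\dot S=(A^TA)^{-1}.
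$$
When $\eta$ ranges over $\R^d$ and $S$ over all symmetric matrices, the linear forms $\eta\cdot(a+Sb)$ are dense in the dual of $\R^{2d}$, so their $j$-th powers span. Finitely many matrices $S_1,\dots,S_N$ suffice for this, and the $N$-tuples which suffice form a non-empty Zariski open set. We can thus find a curve $\tilde S$ of symmetric matrices, $C^\infty$ close to $S$, whose values at $N$ times of $J'$ form such a tuple.

It remains to realize $\tilde S$. Let $C(t)$ be the inverse of $d\tilde S/dt$. Let $\tilde A$ be a solution, close to $A$, of the differential equation $2\tilde A^T\,d\tilde A/dt=\dot C$, with $\tilde A^T\tilde A=C$ at one time, and therefore at all times. Differentiating this equation shows that $\tilde R:=-(d^2\tilde A/dt^2)\tilde A^{-1}$ is symmetric. A direct computation shows that $\tilde A\tilde S$ solves the Jacobi equation of $\tilde R$, as does $\tilde A$. Finally, $\tilde R$ is $C^\infty$ close to $R$ on $J'$, so $R-\tilde R=\partial^2_xv(t,0)$ on $J'$ for a small admissible potential $v$.
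\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-tors}]
We take symplectic coordinates $(x,y)$ centered at $z_0$ in which the Lagrangian submanifold is $\{y=0\}$. As $F$ is symplectic,
$$
F(x,y)=\big(x+A(x)y,\ y\big)+O(|y|^2),
$$
with $A(x)$ symmetric. After composing $F$ with a small linear shear, we can assume that $A(0)$ is invertible. After a linear change of coordinates, $A(0)$ is diagonal with entries $\sigma_i=\pm1$. We consider the polynomials
$$
V_c(x)=\sum_{k\in\mathbb N^d,\ 2\leq2|k|\leq m+1}c_kx^{2k},
$$
and let $F_{\epsilon,c}$ be $F$ followed by $(x,y)\mapsto(x,y-\epsilon^2\nabla V_c(x))$.

In the coordinates $(x,y/\epsilon)$, the map $F_{\epsilon,c}$ is still symplectic. It extends smoothly to $\epsilon=0$, where it is the identity. For small $\epsilon$, its $m$-jet is therefore the time $\epsilon$ map of a polynomial Hamiltonian $H_{\epsilon,c}$ which is smooth in $(\epsilon,c)$. Differentiating at $\epsilon=0$, we find
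$$
H_{0,c}=\tfrac12\langle A(x)y,y\rangle+V_c(x)\quad\text{up to degree }m+1 .
$$
The integers $\omega_i=(m+2)^i$ satisfy no relation $k\cdot\omega=0$ with $0<|k|\leq m+1$. If the coefficient of $x_i^2$ in $V_c$ is close to $\sigma_i\omega_i^2/2$ and $\epsilon$ is small, then $H_{\epsilon,c}$ has a Birkhoff normal form $\sum b_k(\epsilon,c)I^k$ up to degree $m+1$, with smooth coefficients.

At $\epsilon=0$, the map $c\mapsto b$ is triangular. If $k$ is the $i$-th basis vector, then $b_k=\sigma_i\sqrt{2\sigma_ic_k}$. If $|k|\geq2$, the average of $x^{2k}$ over the angles is a positive multiple of $I^k$. So $b_k$ is a positive multiple of $c_k$ plus a function of the $c_{k'}$ with $|k'|<|k|$. Consequently there is $c^0$ for which the normal form is $\sum\sigma_i\omega_iI_i$, and $\partial_cb(0,c^0)$ is invertible.

The implicit function theorem gives $c(\epsilon)\to c^0$ such that $H_{\epsilon,c(\epsilon)}$ has this same linear normal form. The $m$-jet of $F_{\epsilon,c(\epsilon)}$ is then conjugate to the rotation of angles $\epsilon\sigma_i\omega_i$. The conjugacy multiplies the symplectic form by a positive constant, and we make it symplectic by composing with a homothety. For $\epsilon=2\pi/N$ with $N$ a large integer, the rotation has finite order and simple eigenvalues. Since $F_{\epsilon,c(\epsilon)}\to F$, the lemma is proved.
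\end{proof}

\section{Discs of closed geodesics and entropy.}\label{sec-ent}

Theorem \ref{thm-ent} relies on the following theorem of Berger and Turaev \cite{BT}: \emph{the identity of the closed disc is a $C^\infty$ limit of area preserving diffeomorphisms which have positive entropy with respect to the area.} By extending their generating functions, we view these maps as symplectic diffeomorphisms of the plane, close to the identity and supported in a given neighborhood of the disc.

If an iterate of a return map preserves a disc and has positive entropy on it, then the geodesic flow has positive Liouville entropy. This follows from Abramov's formula, since the orbits issued from the disc fill an invariant set of positive measure.

\begin{proof}[Proof of Theorem \ref{thm-ent}(a)]
A great circle of the round metric $g_0$ of $S^2$ is focusing, and $P_0$ is the identity. We apply Theorem \ref{thm-map} to a map of Berger and Turaev supported inside $D$. This gives arbitrarily small functions $u$ such that $g_1=e^{2u}g_0$ has positive Liouville entropy.

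For $n\geq3$, we parametrize a dense open subset of $S^n\subset\R^3\times\R^{n-2}$ by $(\sqrt{1-|y|^2}\,\theta,y)$, with $\theta\in S^2$ and $|y|<1$. The round metric is $g_B+(1-|y|^2)g_0$, where $g_B$ is a metric on the unit ball. We replace it by
$$
g_B+(1-|y|^2)e^{2\chi(y)u(\theta)}g_0,
$$
where $\chi$ is compactly supported in the open ball and equal to $1$ for $|y|\leq1/2$. This is a smooth metric on $S^n$, close to the round one.

In the region $|y|<1/2$, the $g_1$-norm $c$ of the momentum conjugate to $\theta$ is a first integral, and $c^2\leq1-|y|^2$ along unit speed geodesics. The open set $\{|y|<1/2,\ c^2>3/4\}$ is thus invariant. In this set, the motion of $y$ depends only on $c$ and on its own initial conditions, while $\theta$ describes a geodesic of $g_1$ at the speed $c/(1-|y|^2)\geq c$. By Pesin's formula, the geodesic flow of $g_1$ has a positive Lyapunov exponent on a set of positive measure. Considering the variations which leave $c$ and the motion of $y$ unchanged, we see that the same holds on $S^n$. A second application of Pesin's formula concludes the proof.
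\end{proof}

Part (b) is contained in the next statement.

\begin{proposition}\label{prop-disc}
Let $(M,g)$ be a surface with an elliptic closed geodesic, and let $U$ be a neighborhood of $0$ in $C^\infty(M)$. There exists $u\in U$ such that $e^{2u}g$ has a closed geodesic whose return map is a germ of finite order. There also exists $u\in U$ such that $e^{2u}g$ has positive Liouville entropy.
\end{proposition}

\begin{proof}
We first reduce to the case where the elliptic geodesic $\gamma$ is focusing. The Jacobi equation of $\gamma$ has conjugate points on $\R$, for otherwise its Green bundle would be a line invariant under $dP_0(0)$. By periodicity and Sturm's separation theorem, there is $q_0$ such that each solution has at least two zeros in $]0,q_0T[$. This is an open condition. By Theorem \ref{thm-jet} and Remark \ref{rem-wind}, a small conformal change thus produces a primitive elliptic closed geodesic $\gamma'$, of length $T'$, each of whose normal Jacobi fields has at least two zeros in $]0,T'[$.

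Let $Z\subset\,]0,T'[$ be the finite set of times which are not neat for $\gamma'$. Using an admissible potential, we add $\epsilon\beta(t)$ to the curvature along $\gamma'$, where $\beta\geq0$ has compact support in $]0,T'[\,-Z$ and vanishes identically on no component of this set. If the first time conjugate to some $t\in Z$ belongs to $Z$, it moves strictly to the left, by Sturm's comparison theorem. For small $\epsilon>0$, no non-zero Jacobi field has two consecutive zeros in $Z$. Then $\gamma'$ is focusing, and it is still elliptic.

We now assume that $\gamma$ is elliptic and focusing, and take $D\subset D'$ from Theorem \ref{thm-map}. There exist $m\geq1$ and a $C^m$ open neighborhood $\mathcal V$ of $P_0$, among smooth symplectic embeddings of $D'$, each element of which coincides on $D$ with some $P_u$, $u\in U$.

By Theorem \ref{thm-jet} and Remark \ref{rem-wind}, $\mathcal V$ contains a map $P$ with a periodic point $z_0$, of minimal period $q$, whose orbit is interior to $D$, and such that $j^m_{z_0}P^q=j^m_{z_0}Q$. Here $Q$ is a symplectic germ conjugate to a rotation of finite order $N$. The generating function of $P^{-q}\circ Q$ is $O(|z-z_0|^{m+2})$. Cutting it off at scale $\rho$, we get a symplectic map $\Gamma$ supported near $z_0$, equal to $P^{-q}\circ Q$ in a smaller neighborhood, and at $C^m$ distance $O(\rho)$ from the identity. For small $\rho$, the map $P'=P\circ\Gamma$ belongs to $\mathcal V$, and $(P')^q=Q$ near $z_0$. This proves the first claim.

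The points close to $z_0$ and different from it have minimal period $qN$ under $P'$. We take a small closed disc $\Delta$ of such points, with a neighborhood which is disjoint from its first $qN-1$ images. Let $f$ be a map of Berger and Turaev for $\Delta$, supported in this neighborhood and so close to the identity that $P'\circ f\in\mathcal V$. The orbits of $\Delta$ under $P'\circ f$ stay in $D$, and $(P'\circ f)^{qN}=f$ on $\Delta$. This proves the second claim.
\end{proof}

\section{Clusters of eigenvalues.}\label{sec-weyl}

It remains to prove Theorem \ref{thm-weyl}. A periodic geodesic flow forces the eigenvalues to cluster near an arithmetic progression \cite{DG}. We need the following local form of this fact.

\begin{proposition}\label{prop-cluster}
If $g$ has a closed geodesic which is periodic to order $m>8n$, then $E_g(\lambda)$ is not $o(\lambda^{n-1-4n/m})$. If $g$ has a closed geodesic whose return map is a germ of finite order, then $E_g(\lambda)$ is not $o(\lambda^{n-1})$.
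\end{proposition}

We derive the theorem before proving the proposition.

\begin{proof}[Proof of Theorem \ref{thm-weyl}]
Let us check that $\mE$ meets each conformal class. An embedded closed curve becomes a geodesic $\gamma$ if we suitably prescribe the normal derivative of the conformal factor along it. Adding an admissible potential, we can then arrange that $R(t)=\omega^2\mathrm{Id}$, for any given $\omega>0$. In the complex coordinate $\omega^{1/2}x+i\omega^{-1/2}\xi$, the linearized return map is the unitary matrix $e^{-i\omega T}O$, where $O$ is the holonomy. For $\omega$ outside of a discrete set, this matrix has no two eigenvalues, distinct or not, with product $1$. By Krein's criterion, all nearby symplectic matrices then have their spectrum on the unit circle. Lemma \ref{lem-sub} allows us to make the spectrum simple, so that $\gamma$ becomes elliptic.

For a positive continuous function $\phi$, the set
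$$
\mF(\phi)=\{g\in\mE:\ |E_g(\lambda)|\leq\phi(\lambda)\text{ for all }\lambda\geq1\}
$$
is closed in $\mE$. Indeed, the eigenvalues depend continuously on $g$, so the inequality passes to the limit at each $\lambda$ which is not one of the $\lambda_j$ of the limit metric. It extends to all $\lambda$ by right continuity.

For each integer $k\geq1$, the set $\mF(k\lambda^{n-1-1/k})$ has empty interior, by Theorem \ref{thm-jet} and Proposition \ref{prop-cluster} applied with $m>8nk$. If $n=2$, the set $\mF(k\varepsilon(\lambda)\lambda)$ has empty interior, by Propositions \ref{prop-disc} and \ref{prop-cluster}. Removing these sets gives (a) and (b).

Finally, consider the metrics of $\mE$ which, for some $T\geq k$, have more than $k\Psi(T)$ non-degenerate primitive closed geodesics of length less than $T$. They form an open set, since non-degenerate closed orbits persist. This set is dense: we apply Theorem \ref{thm-jet}, set $T=\max(L,k)$, and only then choose $p>k\Psi(T)$. Removing its complement for each $k$ gives (c).
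\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-cluster}]
Let $N$ be such that $P_0^N(z)=z+O(|z|^{m+1})$, and let $T_*=NT$. If $\alpha$ is the restriction of the Liouville form to the section, the differential of the $N$-th return time is $(P_0^N)^*\alpha-\alpha=O(|z|^m)$. This return time is thus $T_*+O(|z|^{m+1})$. It follows that the time $T_*$ map $\Phi$ of the homogeneous geodesic flow on $T^*M-0$ has the same $m$-jet as the identity at a point of the orbit. In the second case of the statement, $\Phi$ is the identity near this point.

We take local coordinates $y\in\R^n$ in which this point is $(0,\eta_0)$, with $|\eta_0|=1$. Let $S(y,\eta)$ be the generating function of $\Phi$ which is homogeneous of degree one. Setting $\varrho=|y|+\big|\eta/|\eta|-\eta_0\big|$, and using $S=\eta\cdot\partial_\eta S$, we have
$$
S(y,\eta)=y\cdot\eta+O(|\eta|\varrho^{m+1}),\qquad\det\partial_y\partial_\eta S=1+O(\varrho^m).
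$$
We use the following classical description of the wave group on half-densities, see \cite{DG} or \cite[\S29.1]{Ho}. The unitary operator $\mathcal U=e^{-iT_*\sqrt{-\Delta_g}}$ is a Fourier integral operator of order $0$ associated with the graph of $\Phi$. Since the subprincipal symbol of $\sqrt{-\Delta_g}$ vanishes, its principal symbol is the canonical half-density of this graph, times a locally constant Maslov factor. Microlocally near $(0,\eta_0)$, this means that
$$
\mathcal Uf(y)=(2\pi)^{-n}\int e^{iS(y,\eta)}a(y,\eta)\hat f(\eta)\,d\eta,\qquad
a=\vartheta\,|\det\partial_y\partial_\eta S|^{1/2}+O(|\eta|^{-1}),
$$
where $\vartheta$ is a constant of modulus one.

Let $\lambda$ be large. We set $r=\lambda^{-2/m}$ in the first case, and take for $r$ a small constant in the second case. In both cases,
\begin{equation}\label{eq-amp}
e^{i(S-y\cdot\eta)}a=\vartheta+O(\lambda^{-1})\qquad\text{for }|y|\leq r,\quad|\eta-\lambda\eta_0|\leq2r\lambda .
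\end{equation}
Let $\chi$ be a smooth function supported in the unit ball, with $\|\chi\|_{L^2}=1$. We consider the unit vectors
$$
f_\eta(y)=r^{-n/2}\chi(y/r)e^{i\eta\cdot y},\qquad\eta\in r^{-1}\Z^n,\quad|\eta-\lambda\eta_0|\leq r\lambda .
$$
There are at least $c\,(r^2\lambda)^n$ of them. The exponentials are orthogonal on a cube of side $2\pi r$, so Bessel's inequality gives
\begin{equation}\label{eq-bessel}
\sum_\eta|\langle f_\eta,e\rangle|^2\leq C\|e\|^2\qquad\text{for all }e\in L^2 .
\end{equation}

Since $r^2\lambda$ is at least a positive power of $\lambda$, the frequencies of $f_\eta$ outside of the region (\ref{eq-amp}) contribute $O(\lambda^{-\infty})$. Moreover $\|f_\eta\|_{L^1}\|\hat f_\eta\|_{L^1}$ is constant. Hence $\langle\mathcal Uf_\eta,f_\eta\rangle=\vartheta+O(\lambda^{-1})$ and, as $\mathcal U$ is unitary,
$$
\|(\mathcal U-\vartheta)f_\eta\|^2=O(\lambda^{-1}).
$$
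We also have $\|\sqrt{-\Delta_g}f_\eta\|=O(\lambda)$. By Chebyshev's inequality, if $C_1$ is large enough, at least half of the mass of each $f_\eta$ is carried by the eigenfunctions such that
\begin{equation}\label{eq-window}
\lambda_j\leq C_1\lambda,\qquad|e^{-iT_*\lambda_j}-\vartheta|\leq C_1\lambda^{-1/2}.
\end{equation}
Summing over $\eta$ and applying (\ref{eq-bessel}) to each eigenfunction, we find that at least $c\,r^{2n}\lambda^n$ indices $j$ satisfy (\ref{eq-window}).

On the other hand, (\ref{eq-window}) confines $\lambda_j$ to $O(\lambda)$ intervals of length $O(\lambda^{-1/2})$. Counting the eigenvalues in these intervals with the definition of $E_g$, we obtain
$$
c\,r^{2n}\lambda^n\leq C\lambda^{n-1/2}+C\lambda\Big(1+\sup_{[0,C_1\lambda]}|E_g|\Big).
$$
In the first case $r^{2n}=\lambda^{-4n/m}$ with $4n/m<1/2$, and in the second case $r$ is constant. So the supremum is at least $c'r^{2n}\lambda^{n-1}$ for all large $\lambda$, which proves both claims.
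\end{proof}

\end{document}
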